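\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{subproof}[1][\proofname]{\begin{proof}[#1]\renewcommand{\qedsymbol}{$\lozenge$}}{\end{proof}}

\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\T}{\mathfrak{t}}
\newcommand{\tc}{\mathfrak{t}_{co}}
\newcommand{\tw}{\mathfrak{t}_{w}}
\newcommand{\nd}{\mathcal{N}_{\mathfrak{t}}(1)}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}

\title[Homeomorphism groups are minimal except in dimension three]{The compact-open topology on the homeomorphism group of a manifold without boundary is minimal exactly when the dimension is not three}
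\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which manifolds without boundary have a minimal homeomorphism group. In every dimension other than $3$, with no smoothability assumption, the compact-open topology cannot be weakened to another Hausdorff group topology. The same holds for Hilbert cube manifolds, which answers a question of Uspenskij. For every $3$-manifold, by contrast, we construct a strictly coarser metrizable group topology, in which pushing a point along a sufficiently knotted tube is a small move. Diffeomorphism groups obey the same dichotomy.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

This paper is concerned with the following property.

\begin{definition}
A Hausdorff group topology is \textbf{minimal} if it contains no other Hausdorff group topology on the same group.
\end{definition}

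Compact groups are minimal, and so are some very large groups, such as the infinite symmetric groups. An account of the subject can be found in \cite{DM}.

Write $\HH(M)$ for the group of homeomorphisms of a space $M$. The compact-open topology $\tc$, on $\HH(M)$ or on a subgroup, has as a subbase the sets $[K,U]=\{g\mid gK\subseteq U\}$, with $K$ compact and $U$ open.

\begin{fact}[Arens \cite{Arens}]
The topology $\tc$ makes $\HH(M)$ a topological group whenever $M$ is locally compact, locally connected and Hausdorff.
\end{fact}

Our manifolds are topological, non-empty, Hausdorff and second countable. They need not be compact or connected. By a manifold without boundary of dimension $\infty$ we mean a space locally homeomorphic to the Hilbert cube $Q=[-1,1]^{\mathbb N}$. We let $\HH_{c0}(M)$ be the group of homeomorphisms joined to the identity by a compactly supported isotopy. For a smooth finite-dimensional $M$, we let $\DD_{c0}(M)$ be its smooth analogue.

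The problem of deciding for which manifolds $\HH(M)$ is minimal is posed, in the compact case, in \cite[Question 4.28]{DM}. Gartside and Glyn \cite{GG} proved minimality in dimension $1$. It fails for compact manifolds of dimension at least $2$ with non-empty boundary, by work of Gamarnik \cite{Gam} and of Chang and Gartside \cite{CG}. De la Nuez Gonz\'alez proved it for surfaces without boundary in \cite{dlN1}. In \cite{dlN2} he extended this to connected smooth manifolds without boundary, in dimensions other than $3$ and $4$ for homeomorphism groups, and in dimensions $2$ and at least $4$ for diffeomorphism groups. This leaves dimension $3$ in both categories, as well as the homeomorphism groups of $4$-manifolds, of non-smoothable manifolds and of Hilbert cube manifolds. We settle all these cases.

\begin{theorem}\label{t:main}
Let $M$ be a manifold without boundary of dimension $n$, where $1\leq n\leq\infty$. Let $G\leq\HH(M)$ be a group which contains $\HH_{c0}(M)$, or which contains $\DD_{c0}(M)$ for some smooth structure on $M$.
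\begin{enumerate}[(1)]
\item If $n\neq3$, then the compact-open topology on $G$ is minimal.
\item If $n=3$, then $G$ admits a metrizable group topology strictly coarser than the compact-open topology.
\end{enumerate}
\end{theorem}

Van Mill \cite{vM} showed that the homeomorphism groups of the Menger continua are not minimal. The corresponding question for the Hilbert cube was raised by Uspenskij \cite{Usp} (see also \cite[Section 1]{MP}), and the case $n=\infty$ answers it.

\begin{corollary}
The homeomorphism group of the Hilbert cube is minimal.
\end{corollary}

Mann \cite{Mann} proved that for a compact finite-dimensional manifold $M$ every homomorphism from $\HH(M)$ to a separable topological group is continuous. Thus the separable group topologies on $\HH(M)$ are precisely the group topologies coarser than $\tc$, and we obtain:

\begin{corollary}
Let $M$ be a closed manifold of dimension $1\leq n<\infty$. The group $\HH(M)$ has a unique separable Hausdorff group topology if and only if $n\neq3$.
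\end{corollary}

If $M$ has boundary, restriction embeds $\HH(M)$ in $\HH(M\setminus\partial M)$ as a group containing $\HH_{c0}(M\setminus\partial M)$. Let $\tc^{\partial}$ be the topology that $\HH(M)$ inherits in this way. Together with the results of \cite{GG} and \cite{CG} quoted above, Theorem \ref{t:main} gives the following.

\begin{corollary}
Let $M$ be a manifold of dimension $1\leq n<\infty$, possibly with boundary. Then $\tc^{\partial}$ is minimal if and only if $n\neq3$. If $M$ is compact, then $\tc$ is minimal on $\HH(M)$ if and only if either $n=1$, or $\partial M=\emptyset$ and $n\neq3$.
\end{corollary}

\medskip
\paragraph{\bf Outline of the proof}
Section \ref{s:prelim} collects notation and standard facts. For part (1) we suppose that $\T\subsetneq\tc$ is a Hausdorff group topology. In Section \ref{s:segments} we show that each $\T$-neighbourhood of the identity contains all elements supported close enough to a given segment. In Section \ref{s:shears} we deduce that some non-trivial element lies in all these neighbourhoods. The plan of treating arcs first and then inducting on dimension is that of \cite{dlN2}, where dimension $3$ is also excluded at the stage of arcs. The use of point-pushing maps comes from \cite{dlN1}. The two steps are carried out differently here, inside a single chart and without stabilizers of graphs or complexes, and this is what removes the need for a smooth structure or for finite dimension. No result of those papers is assumed.

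Part (2) shows that knotting of arcs is a real obstruction. In Section \ref{s:knots} we measure the width of a Hopf band with respect to a function on $M$. We prove that a push along a tube tied in many tiny knots hardly changes the width of any band. The reason is that an arc across a Hopf band cannot run through a knot. The tubes are in the spirit of Bing's wild curves \cite{Bing}, and the width is a min-max of the kind familiar from Aarnes's quasi-states \cite{Aarnes}. In Section \ref{s:conclusion} we build the coarser topology from these widths.

\section{Preliminaries}\label{s:prelim}

We fix $M$, $n$ and $G$ as in Theorem \ref{t:main}. The support of a homeomorphism or of a function is always taken to be closed. For an open set $O\subseteq M$, let $G_O$ be the group of elements of $G$ whose support is a compact subset of $O$. Note that $gG_Og^{-1}=G_{gO}$ for $g\in G$.

\medskip
\paragraph{\bf The Hilbert cube}
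The space $Q$ is homogeneous (Keller \cite{Keller}) and all its homeomorphisms are isotopic to the identity (Wong \cite{Wong}). Hence:

\begin{fact}\label{f:Q}
For any $y\in Q$ there is an isotopy $(s_r)_{r\in[0,1]}$ of $Q$ with $s_0=\id$ and $s_1(y)=0$.
\end{fact}

\paragraph{\bf Charts}
Put $R^m=(-1,1)^m$. If $n=\infty$, put $Q_m=\prod_{i>m}[-1,1]$. Every point of $M$ is the origin of a \textbf{chart}, by which we mean an open set $X\subseteq M$ with an identification of one of the following kinds:
\begin{itemize}
\item $X=R^n$ and $\DD_{c0}(X)\leq G$, if $n<\infty$;
\item $X=R^d\times Q_d$ for some $d\geq4$ and $\HH_{c0}(X)\leq G$, if $n=\infty$.
\end{itemize}
In the second case this follows from Fact \ref{f:Q}. We give $X$ the metric $\sup_i2^{-i}|x_i-y_i|$.

To treat the two cases together, we agree that the letter $m$ stands for $n$ if $n<\infty$, in which case $Q_m$ is a point, and for an integer $m\geq d$ if $n=\infty$. We identify $R^m$ with $R^m\times\{0\}\subseteq X$ and let $X_0=\bigcup_mR^m$. This is a dense convex subset of $X$, equal to $X$ if $n<\infty$. A \textbf{box} is a set $C\times Q_m$, where $C\subseteq R^m$ is a product of open intervals. Each point of $X_0$ has a base of neighbourhoods consisting of boxes. Each $f\in\DD_{c0}(R^m)$ gives an element $f\times\id_{Q_m}$ of $G$.

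\medskip
\paragraph{\bf Arcs}
Suppose an open set $O\subseteq X$ contains a compact subset $K$ of some $R^{m_0}$. Then for large $m$ it contains $U\times Q_m$ for some neighbourhood $U$ of $K$ in $R^m$. Using flows of vector fields supported in $U$, one obtains:

\begin{fact}\label{f:push}
Let $O\subseteq X$ be open.
\begin{enumerate}[(a)]
\item If $O$ is connected, any two distinct points of $O\cap X_0$ are joined by a polygonal arc in $O\cap X_0$, and some element of $G_O$ takes one to the other.
\item If a smooth arc in $R^m$ is a concatenation $\gamma*\gamma'$ of two arcs and $\gamma'\subseteq O$, then some element of $G_O$ maps $\gamma\cup\gamma'$ onto $\gamma$.
\end{enumerate}
\end{fact}

The next fact is the only place where the hypothesis $n\neq3$ is used.

\begin{fact}\label{f:unknot}
Let $C\subseteq\R^m$ be a product of bounded open intervals, with $m\neq3$. Let $S$ be a segment parallel to the first axis which joins two opposite faces of $C$ and has its interior in $C$. Let $\alpha$ be a smooth arc with the same endpoints, with interior in $C$, which agrees with $S$ near the endpoints. Then $\alpha=aS$ for some $a\in\DD_{c0}(C)$.
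\end{fact}

This is trivial for $m=1$, and for $m=2$ it is a form of the smooth Sch\"onflies theorem (see \cite[Section 1.2]{FM}). For $m\geq4$, a generic homotopy between the arcs is an isotopy, and the isotopy extension theorem applies (see \cite{Hirsch}).

\medskip
\paragraph{\bf Functions on an annulus}
Let $A$ be a compact smooth annulus. A \textbf{core curve} is a smooth essential simple closed curve in the interior of $A$. A \textbf{spanning arc} is a smooth arc joining the two boundary circles. For a continuous function $F:A\to\R$ let
\[
\ell(F)=\inf_c\max_cF,\qquad w(F)=\max\{0,\,-\ell(-F)-\ell(F)\},
\]
where $c$ ranges over core curves. Since $-\ell(-F)=\sup_c\min_cF$, the \textbf{width} $w(F)$ measures how far apart $F$ can hold two core curves. Clearly
\begin{equation}\label{e:lip}
w(-F)=w(F),\qquad |w(F)-w(F')|\leq2\|F-F'\|_\infty .
\end{equation}

\begin{observation}\label{o:dual}
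If $\ell(F)>s$, then $F>s$ along some spanning arc.
\end{observation}
\begin{proof}
Take $s<s'<\ell(F)$ and let $Z=\{F\geq s'\}$. Suppose no component of $Z$ meets both boundary circles. Then $Z\cup\partial A$ splits into two disjoint compact sets, each containing one of the circles. A regular level set of a smooth function separating these sets contains a core curve that misses $Z$, contrary to $s'<\ell(F)$. So some component of $Z$ meets both circles, and the component of the open set $\{F>s\}$ containing it contains a spanning arc.
\end{proof}

\paragraph{\bf Knotted blocks}
Let $n=3$. A \textbf{knotted block} is a closed cube $B$ in a chart, together with a smooth tunnel $T\cong D^2\times[0,1]$ in $B$. The tunnel meets $\partial B$ exactly in its two end disks, which lie in opposite faces, and it is tied in a trefoil. Thus $E=\overline{B\setminus T}$ is a trefoil exterior, and the torus $\partial E$ is $\pi_1$-injective in $E$ (see \cite{Rolfsen}). We call $D=D^2\times\{\frac12\}$ the \textbf{meridian disk}. If a path $\rho$ misses $\partial D$ and has its endpoints off $D$, we write $\rho\cdot D\in\Z/2$ for the homological intersection number. All intersection numbers are taken modulo $2$, so orientability plays no role.

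\section{Neighbourhoods of the identity contain the elements supported near a segment}\label{s:segments}

In this section and the next, $\T$ is a Hausdorff group topology on $G$ strictly coarser than $\tc$. We write $\nd$ for the collection of symmetric $\T$-neighbourhoods of the identity. The inclusion $\T\subseteq\tc$ will be used in the following form.

\begin{observation}\label{o:eps}
For any $\V\in\nd$ and any compact subset $K$ of a chart there is $\epsilon(\V,K)>0$ such that $\V$ contains every element of $G$ which is supported in $K$ and moves all points by less than $\epsilon(\V,K)$.
\end{observation}

\begin{definition}
An open set $O\subseteq M$ is \textbf{$\V$-small} if $G_O\subseteq\V$. A compact set is \textbf{negligible} if it has a $\V$-small neighbourhood for every $\V\in\nd$.
\end{definition}

Open subsets of $\V$-small sets are $\V$-small, and points are negligible by Observation \ref{o:eps}. If $O$ is $\V$-small and $g\in G$, then $gO$ is $g\V g^{-1}$-small. In particular, $G$ takes negligible sets to negligible sets.

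Call a pair $(p,U)$, where $U$ is a neighbourhood of $p\in M$, \textbf{unstable} if $\V B\nsubseteq U$ for all $\V\in\nd$ and all neighbourhoods $B$ of $p$. An unstable pair exists. Otherwise, by compactness, every set $[K,U]$ with $K\subseteq U$ would be a $\T$-neighbourhood of the identity, and $\T$ would equal $\tc$. Instability is preserved by the action of $G$ and by shrinking $U$.

Fix a chart $X$ whose origin belongs to an unstable pair. By Fact \ref{f:push}(a), the pair $(x,U)$ is unstable for every $x\in X_0$ and every sufficiently small neighbourhood $U$ of $x$.

The following commutator argument is standard; compare \cite{GG} and \cite[Theorem 3.4]{MP}.

\begin{lemma}\label{l:comm}
For every non-empty open set $B\subseteq X$ there is $\V\in\nd$ such that $gB\cap B\neq\emptyset$ for all $g\in\V$.
\end{lemma}
\begin{proof}
Choose $a,b\in G_B$ that do not commute. Since $\T$ is Hausdorff, the set of $g$ with $[gag^{-1},b]\neq1$ is a $\T$-open set containing $1$. For such $g$ the supports of $gag^{-1}$ and $b$ must meet.
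\end{proof}

\begin{lemma}\label{l:join}
Let $C\subseteq X$ be a box, $x,y\in C\cap X_0$ and $\V\in\nd$. Then there is a connected $\V$-small open set $O$ with $\{x,y\}\subseteq O\subseteq C$.
\end{lemma}
\begin{proof}
We may assume $x\neq y$. Choose a compact convex neighbourhood $U\subseteq C\setminus\{y\}$ of $x$ such that $(x,U)$ is unstable, and let $\partial U$ be its frontier. For $\W\in\nd$, let $Z_\W$ be the set of points of $\partial U$ that lie, together with $x$, in a connected $\W$-small open subset of $C$.

\begin{claim}
$Z_\W\neq\emptyset$.
\end{claim}
\begin{subproof}
Take $\W_0\in\nd$ with $\W_0^5\subseteq\W$ and a connected $\W_0$-small open neighbourhood $B\subseteq U$ of $x$. By instability and Lemma \ref{l:comm}, there is $g\in\W_0$ such that $gB$ meets $B$ and is not contained in $U$. Hence $gB$ contains a path in $U$ from $B$ to $\partial U$. The component $O'$ of $gB\cap C$ containing this path is $\W_0^3$-small. Let $k\in G_B$ take some point of $O'\cap B\cap X_0$ to $x$. Then $kO'$ is a connected $\W_0^5$-small open subset of $C$ containing $x$. It still meets $\partial U$, since $k$ fixes $\partial U$ pointwise.
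\end{subproof}

The sets $Z_\W$ decrease with $\W$, so by compactness some $q\in\partial U$ lies in the closure of all of them.

If $n=1$, then $\partial U$ is finite and $q$ lies in every $Z_\W$. Choose $\psi\in G_C$ with $\psi\{x,q\}=\{x,y\}$, and take for $O$ the image under $\psi$ of a connected $\psi^{-1}\V\psi$-small open subset of $C$ containing $x$ and $q$.

If $n>1$, then $C\setminus\{q\}$ is connected, so there is $\psi\in G_{C\setminus\{q\}}$ with $\psi x=y$. Take $\W\in\nd$ with $\W^3\subseteq\V$. As $\psi$ is the identity near $q$, there is a connected $(\W\cap\psi^{-1}\W\psi)$-small open set $O_1\subseteq C$ which contains $x$ and a fixed point of $\psi$. Then $O_1$ and $O_2=\psi O_1\subseteq C$ are both $\W$-small, they meet, and $y\in O_2$. If $x\in O_2$, take $O=O_2$. Otherwise let $k\in G_{O_2}$ take a point of $O_1\cap O_2\cap X_0$ to $y$. It fixes $x$, and the $\W^3$-small set $O=kO_1$ is as required.
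\end{proof}

\begin{lemma}\label{l:segment}
If $n\neq3$, then every compact segment $S\subseteq X$ parallel to the first axis is negligible.
\end{lemma}
\begin{proof}
We first reduce to the case $S\subseteq X_0$. If $n=\infty$, write $S=S'\times\{y\}\subseteq R^d\times Q_d$. Take an isotopy $(s_r)$ of $Q_d$ as in Fact \ref{f:Q} and a compactly supported continuous function $\kappa:R^d\to[0,1]$ equal to $1$ on $S'$. The map $(x',x'')\mapsto(x',s_{\kappa(x')}(x''))$ belongs to $G$ and takes $S$ to $S'\times\{0\}$.

Assume then that $S\subseteq X_0$. Fix $\V\in\nd$ and a compact neighbourhood $K\subseteq X$ of $S$. Subdivide $S$ finely by consecutive points $p_0,\dots,p_N$. We can then choose boxes $C_1,\dots,C_N\subseteq K$ of diameter less than $\epsilon(\V,K)$, such that $C_i$ contains the open segment $(p_{i-1},p_i)$ and has the same projection to the first axis as that segment. These boxes are pairwise disjoint.

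Now that $N$ is fixed, choose $\W\in\nd$ with $\W^{4N+1}\subseteq\V$, and a $\W$-small box $B_i$ around each $p_i$. For $1\leq i\leq N$ pick distinct points $x_i\in B_{i-1}$ and $y_i\in B_i$, in this order along $(p_{i-1},p_i)$. By Lemma \ref{l:join} they lie in a connected $\W$-small open set $O_i\subseteq C_i$.

Take a polygonal arc in $O_i\cap X_0$ from $x_i$ to $y_i$. Let $y_i'$ be its first point on $[y_i,p_i]$, and let $x_i'$ be its last point before $y_i'$ on $[p_{i-1},x_i]$. The segment $[p_{i-1},x_i']$, the subarc from $x_i'$ to $y_i'$ and the segment $[y_i',p_i]$ together form an arc. Rounding its corners gives a smooth arc $\alpha_i$ from $p_{i-1}$ to $p_i$, lying in $R^m$ for large $m$, with the following properties:
\begin{itemize}
\item its interior lies in $C_i$, and it agrees with $S$ near its endpoints;
\item it is a concatenation of three arcs, lying in $B_{i-1}$, $O_i$ and $B_i$ respectively.
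\end{itemize}
Since $m\neq3$, Fact \ref{f:unknot} applied in $C_i\cap R^m$ gives $a_i\in G_{C_i}$ with $a_i[p_{i-1},p_i]=\alpha_i$. The product $a=a_1\cdots a_N$ lies in $\V$ by Observation \ref{o:eps}.

The smooth arc $aS$ is a concatenation $\gamma_0*\dots*\gamma_{2N}$ of arcs lying in the $\W$-small sets $B_0,O_1,B_1,\dots,O_N,B_N$ respectively. For $1\leq j\leq2N$, Fact \ref{f:push}(b) gives $k_j\in\W$ mapping $\gamma_0\cup\dots\cup\gamma_j$ onto $\gamma_0\cup\dots\cup\gamma_{j-1}$. Thus $k=k_1\cdots k_{2N}\in\W^{2N}$ maps $aS$ into $B_0$. The open set $O=(ka)^{-1}B_0$ contains $S$, and
\[
G_O\subseteq a^{-1}k^{-1}\W ka\subseteq\V\,\W^{4N+1}\,\V\subseteq\V^3 .
\]
As $\V$ was arbitrary, $S$ is negligible.
\end{proof}

\section{From segments to shears}\label{s:shears}

We keep $\T$ and $X$ as above and assume $n\neq3$. Separating the first coordinate, write $X=(-1,1)\times Y$. In this section functions and isotopies are understood to be smooth if $n<\infty$ and continuous if $n=\infty$.

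Fix a non-zero smooth vector field on $(-1,1)$ supported in a compact interval $J$, and let $(\varphi_s)_{s\in\R}$ be its flow. To a compactly supported function $\beta:Y\to\R$ we associate the \textbf{shear}
\[
u_\beta(t,y)=(\varphi_{\beta(y)}(t),y).
\]
It is supported in $J\times\operatorname{supp}\beta$, and the isotopy $(u_{r\beta})_{r\in[0,1]}$ shows that it belongs to $G$. We have $u_{\beta+\beta'}=u_\beta u_{\beta'}$, and $u_\beta\neq1$ if $\beta\neq0$.

\begin{definition}
A compact set $K\subseteq Y$ is \textbf{null} if for every $\V\in\nd$ it has a neighbourhood $U$ in $Y$ such that $u_\beta\in\V$ for all $\beta$ supported in $U$.
\end{definition}

\begin{observation}\label{o:null}
Points of $Y$ are null, and so are finite unions of null sets.
\end{observation}
\begin{proof}
The first assertion follows from Lemma \ref{l:segment} applied to $J\times\{y\}$. For the second, let $K_1,\dots,K_k$ be null and take $\W\in\nd$ with $\W^k\subseteq\V$. Let $U_j$ be an open neighbourhood of $K_j$ provided by the definition for $\W$. By a partition of unity, any $\beta$ supported in $\bigcup_jU_j$ is a sum of $k$ functions supported in the respective $U_j$. Hence $u_\beta\in\W^k$.
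\end{proof}

\begin{lemma}\label{l:null}
Every compact subset of $Y$ is null.
\end{lemma}
\begin{proof}
Call a subset of $Y$ a brick if it is a product of compact intervals, possibly degenerate, one for each coordinate. Its rank is the number of non-degenerate factors. Compact subsets of null sets are null, so it is enough to treat two kinds of bricks $K$:
\begin{enumerate}[(I)]
\item bricks of finite rank, by induction on the rank, the case of rank $0$ being covered by Observation \ref{o:null};
\item when $n=\infty$, bricks having $Q_d$ as a factor, with (I) already known.
\end{enumerate}
The same argument serves for the inductive step in (I) and for (II).

Let $L\subseteq Y$ be a brick which is a neighbourhood of $K$, and let $J^+\subseteq(-1,1)$ be a compact interval containing $J$ in its interior. Fix $\V\in\nd$ and put $\epsilon=\epsilon(\V,J^+\times L)$.

\begin{claim}
There are a splitting of the coordinates $Y=Y'\times Y''$, with corresponding splittings $K=K'\times K''$ and $L=L'\times L''$, compact sets $P_1,P_2\subseteq Y''$ whose interiors cover $K''$, and finite sets $F_1,F_2\subseteq Y''$, such that for $e=1,2$:
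\begin{enumerate}[(i)]
\item $K'\times F_e$ is null;
\item for every neighbourhood $U''$ of $F_e$ there is an isotopy $(s_r)_{r\in[0,1]}$ of $Y''$ with $s_0=\id$ and $s_1(P_e)\subseteq U''$, which is supported in $L''$ and moves points by less than $\epsilon$ at all times.
\end{enumerate}
\end{claim}
\begin{subproof}
In case (I), let $Y''$ be a single coordinate in which $K$ is non-degenerate. Cover $K''$ by the interiors of a chain of very short closed intervals contained in the interior of $L''$, in which only consecutive intervals meet. Interiors are taken in $Y''$, which is $(-1,1)$ or $[-1,1]$. Let $P_1$ and $P_2$ be the unions of the odd and of the even intervals. Form $F_e$ by choosing a point in each interval of $P_e$, taking the point $\pm1$ whenever the interval contains it. Contracting each interval towards its chosen point gives (ii). The set $K'\times F_e$ is a finite union of bricks of smaller rank, which gives (i).

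In case (II), let $Y''=K''=L''=Q_m$, where $m$ is so large that this factor has diameter less than $\epsilon$. Put
\[
P_1=\{x_{m+1}\geq-\tfrac12\},\quad P_2=\{x_{m+1}\leq\tfrac12\},\quad F_1=\{v\},\quad F_2=\{-v\},
\]
where $v=(1,0,0,\dots)\in Q_m$. Then $K'\times F_e$ is a brick of finite rank, which gives (i). A basic neighbourhood of $v$ restricts only finitely many coordinates, and these range over a finite-dimensional cube. That cube is a topological ball with the projections of $\pm v$ on its boundary, so it carries a flow with source $-v$ and sink $v$ which attracts every other point to $v$. This flow, multiplied by the identity on the remaining coordinates, moves $P_1$ into the given neighbourhood. The case of $P_2$ is symmetric.
\end{subproof}

By (i), there are open neighbourhoods $U'$ of $K'$ and $U''_e$ of $F_e$ such that $u_\beta\in\V$ whenever $\beta$ is supported in $U'\times U''_e$, for $e=1,2$. We may assume that the closure of $U'$ lies in the interior of $L'$. Choose a function $\kappa:(-1,1)\times Y'\to[0,1]$ supported in $J^+\times L'$ and equal to $1$ on $J\times U'$. With $(s_r)$ given by (ii) for $U''_e$, define
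\[
a_e(t,y',y'')=\bigl(t,\,y',\,s_{\kappa(t,y')}(y'')\bigr).
\]
This is an element of $G$, and it lies in $\V$ by Observation \ref{o:eps}.

If $\beta$ is supported in $U'\times P_e$, then $a_eu_\beta a_e^{-1}=u_{\beta'}$, where $\beta'(y',y'')=\beta(y',s_1^{-1}(y''))$. As $\beta'$ is supported in $U'\times U''_e$, we get $u_\beta\in\V^3$. By a partition of unity, $u_\beta\in\V^6$ for every $\beta$ supported in the neighbourhood $U'\times(\mathring P_1\cup\mathring P_2)$ of $K$. Since $\V$ was arbitrary, $K$ is null.
\end{proof}

\section{Knotted tubes and Hopf bands}\label{s:knots}

In this section $n=3$. Let $\mathbb T\subseteq\R^3\subseteq S^3$ be a standard unknotted torus, and fix a smooth annulus $A\subseteq\mathbb T$ whose core curves have slope $(1,1)$. Any two disjoint core curves of $A$ form a Hopf link. Let $\mathcal E$ be the set of all open topological embeddings $\phi:\R^3\to M$. We think of $\phi|_A$ as a \textbf{Hopf band} in $M$. For a continuous function $f:M\to\R$ we abbreviate $w(f\circ\phi|_A)$ to $w(f\phi)$.

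\begin{lemma}\label{l:key}
Let $c,c'$ be disjoint core curves of $A$, and let $\rho\subseteq A$ be a smooth arc from $c$ to $c'$ whose interior misses both. Let $\phi\in\mathcal E$, and let $(B,T)$ be a knotted block in $M$ with exterior $E$ and meridian disk $D$. If $B\cap\phi(c\cup c')=\emptyset$ and $E\cap\phi(\rho)=\emptyset$, then $\phi(\rho)\cdot D=0$.
\end{lemma}
\begin{proof}
We may assume that $M$ is connected. Put $\Theta_0=c\cup\rho\cup c'$ and $\Theta=\phi(\Theta_0)$.

\begin{claim}
The kernel of $\pi_1(M\setminus\Theta)\to\pi_1(M)$ is a free group.
\end{claim}
\begin{subproof}
The set $\mathbb T\setminus\Theta_0$ is the disjoint union of an open disk and an open annulus of slope $(1,1)$. The annulus carries the fundamental group of each of the two solid tori bounded by $\mathbb T$ in $S^3$. By van Kampen's theorem, $\pi_1(S^3\setminus\Theta_0)\cong(\Z*_\Z\Z)*\Z$ is the free group $\mathbb F_2$. Splitting $M$ along the image under $\phi$ of a large round sphere gives $\pi_1(M\setminus\Theta)\cong\pi_1(M)*\mathbb F_2$. The map to $\pi_1(M)$ is the projection to the first factor, whose kernel is a free product of conjugates of $\mathbb F_2$.
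\end{subproof}

\begin{claim}
The curve $\mu=\partial D$ is null-homotopic in $M\setminus\Theta$.
\end{claim}
\begin{subproof}
We have $E\subseteq M\setminus\Theta$, and $E$ lies in the ball $B$. By the previous claim, the image of $\pi_1(E)$ in $\pi_1(M\setminus\Theta)$ is therefore free. In particular, $\pi_1(\partial E)\cong\Z^2$ does not inject into $\pi_1(M\setminus\Theta)$.

On the other hand, $\pi_1(\partial E)$ injects into $\pi_1(E)$. If it also injected into the fundamental group of the other side $(M\setminus\Theta)\setminus\mathring E$, it would inject into the amalgamated product $\pi_1(M\setminus\Theta)$. Hence some non-trivial class $\mu^a\nu^b\in\pi_1(\partial E)$ dies in $(M\setminus\Theta)\setminus\mathring E$. Here $\nu\subseteq\partial E$ is a curve that runs once along the tunnel and returns along $\partial B$.

Consider the map $M\setminus\mathring E\to\R/\Z$ given by the second coordinate on $T=D^2\times[0,1]$ and by $0$ elsewhere. It is continuous, and has degree $0$ on $\mu$ and $\pm1$ on $\nu$. So $b=0$ and $a\neq0$. Thus $\mu$ has finite order in a free subgroup of $\pi_1(M\setminus\Theta)$, and is trivial there.
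\end{subproof}

The disk $D$ and a null-homotopy of $\mu$ in $M\setminus\Theta$ form a singular sphere $\sigma$ in $M\setminus\phi(c\cup c')$. Its intersection number with $\phi(\rho)$ is $\phi(\rho)\cdot D$. Let $\pi:M\to S^3$ be equal to $\phi^{-1}$ on the image of $\phi$ and to $\infty$ elsewhere. This map is continuous and is a homeomorphism over $\R^3$. So $\pi\sigma$ misses $c\cup c'$, and its intersection number with $\rho$ is again $\phi(\rho)\cdot D$. But the complement of the Hopf link $c\cup c'$ is homotopy equivalent to a torus. Hence $\pi\sigma$ is null-homotopic in it, and the intersection number vanishes.
\end{proof}

We now string knotted blocks together. Fix a chart $X=R^3$ and an integer $N\geq3$, and put
\[
B_i=\Bigl[\frac{i-1}{2N},\frac{i}{2N}\Bigr]\times\Bigl[-\frac1{4N},\frac1{4N}\Bigr]^2\quad(1\leq i\leq N),
\qquad z_i=\Bigl(\frac i{2N},0,0\Bigr)\quad(0\leq i\leq N).
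\]
Make each $B_i$ a knotted block, with a tunnel $T_i$ whose end disks are centred at $z_{i-1}$ and $z_i$. Choose the tunnels to fit together into a single smooth tube $\mathbf T_N=\bigcup_iT_i\cong D^2\times[0,N]$. Write $E_i$ and $D_i$ for the exteriors and the meridian disks.

\begin{lemma}\label{l:width}
Let $h\in\DD_{c0}(\mathring{\mathbf T}_N)$. Suppose that the continuous function $f:M\to\R$ varies by at most $\delta$ on each $B_i$. Then
\[
|w(fh\phi)-w(f\phi)|\leq4\delta\qquad\text{for all }\phi\in\mathcal E.
\]
\end{lemma}
\begin{proof}
Put $F=f\phi|_A$ and $F'=fh\phi|_A$. It suffices to show that $w(F')\geq w(F)-4\delta$, since the reverse inequality follows on replacing $(h,\phi)$ by $(h^{-1},h\phi)$. We may assume $w(F)>4\delta$. It is then enough to prove
\begin{equation}\label{e:goal}
\ell(F')\leq\ell(F)+2\delta,
\end{equation}
because the same inequality for $-f$ gives $\ell(-F')\leq\ell(-F)+2\delta$.

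Suppose \eqref{e:goal} fails. Both $\ell(F')$ and $-\ell(-F)$ then exceed $\ell(F)+2\delta$, so there is $r\in\R$ with
\[
\ell(F)<r-\delta,\qquad r+\delta<\min\{\ell(F'),\,-\ell(-F)\}.
\]
Choose core curves $c$ and $c'$ with $F<r-\delta$ on $c$ and $F>r+\delta$ on $c'$. They are disjoint. By Observation \ref{o:dual} there is a spanning arc on which $F'>r+\delta$. It meets both curves, so it contains a subarc $\rho$ from $c$ to $c'$ whose interior misses them. Let $\bar\rho=\phi(\rho)$, with endpoints $x\in\phi(c)$ and $x'\in\phi(c')$. Then
\begin{equation}\label{e:levels}
f(x)<r-\delta,\qquad f(x')>r+\delta,\qquad f>r+\delta\ \text{ on }h\bar\rho .
\end{equation}

Let $I$ be the set of indices $i$ for which exactly one of $f(z_{i-1})$ and $f(z_i)$ is less than $r$. For $i\in I$ the function $f$ takes the value $r$ on $B_i$, so $|f-r|\leq\delta$ on $B_i$. Hence $B_i$ misses $\phi(c\cup c')$ and $h\bar\rho$. As $h$ fixes $E_i$ pointwise, $E_i$ also misses $\bar\rho$. Lemma \ref{l:key} now gives
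\begin{equation}\label{e:zero}
\bar\rho\cdot D_i=0=h\bar\rho\cdot D_i\qquad(i\in I).
\end{equation}

\begin{claim}\label{c:parity}
Let $\lambda$ be a path in $\mathring{\mathbf T}_N$ with $|f-r|>\delta$ at both endpoints. Then $\sum_{i\in I}\lambda\cdot D_i=1$ if and only if $f-r$ has opposite signs at the two endpoints.
\end{claim}
\begin{subproof}
Suppose the endpoints lie in $B_j$ and $B_k$, with $j\leq k$. Then $j,k\notin I$, and $f-r$ has constant sign on each of $B_j$ and $B_k$. For $i\in I$ we have $\lambda\cdot D_i=1$ exactly when $j<i<k$. The number of such $i$ is the number of times the sequence $f(z_j),\dots,f(z_k)$ passes between $(-\infty,r)$ and $[r,\infty)$.
\end{subproof}

Let $(h^t)$ be an isotopy from the identity to $h$ supported in $\mathring{\mathbf T}_N$, and let $\lambda$ and $\lambda'$ be the tracks of $x$ and $x'$. The paths $h^t\bar\rho$ sweep out a singular square with sides $\bar\rho$, $h\bar\rho$, $\lambda$ and $\lambda'$. For $i\in I$ this square misses $\partial D_i\subseteq E_i$, because $\bar\rho$ misses $E_i$ and every $h^t$ fixes $E_i$ pointwise. So the boundary of the square has intersection number $0$ with $D_i$. In view of \eqref{e:zero},
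\[
\lambda\cdot D_i=\lambda'\cdot D_i\qquad(i\in I).
\]
By \eqref{e:levels}, $hx\neq x$, so $\lambda$ lies in $\mathring{\mathbf T}_N$, and Claim \ref{c:parity} gives $\sum_{i\in I}\lambda\cdot D_i=1$. The path $\lambda'$ is either constant or lies in $\mathring{\mathbf T}_N$, and $f>r+\delta$ at both its endpoints. So $\sum_{i\in I}\lambda'\cdot D_i=0$, a contradiction.
\end{proof}

\section{Concluding the proof}\label{s:conclusion}

\begin{proof}[Proof of Theorem \ref{t:main}(1)]
Suppose that $n\neq3$ and that $\T\subsetneq\tc$ is a Hausdorff group topology on $G$. In the notation of Section \ref{s:shears}, take any compactly supported function $\beta\neq0$ on $Y$. Its support is null by Lemma \ref{l:null}. Hence the non-trivial element $u_\beta$ belongs to every $\V\in\nd$, which is impossible as $\T$ is Hausdorff.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}(2)]
Let $n=3$, and let $C_c(M)$ be the space of compactly supported continuous real functions on $M$. For $f\in C_c(M)$ and $g\in\HH(M)$ define
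\[
\|g\|_f=\sup_{\phi\in\mathcal E}\,|w(fg\phi)-w(f\phi)| .
\]
By \eqref{e:lip} this is at most $2\|fg-f\|_\infty$. Since $\HH(M)$ permutes $\mathcal E$, we have
\[
\|1\|_f=0,\qquad\|g^{-1}\|_f=\|g\|_f,\qquad\|gg'\|_f\leq\|g\|_f+\|g'\|_f,\qquad\|kgk^{-1}\|_f=\|g\|_{fk}.
\]
Therefore the finite intersections of the sets $\{g\mid\|g\|_f<\eta\}$, for $f\in C_c(M)$ and $\eta>0$, form a base of neighbourhoods of the identity for a group topology $\tw$ on $\HH(M)$. As $f$ has compact support, $\|fg-f\|_\infty\to0$ when $g\to1$ in $\tc$. So $\tw\subseteq\tc$.

To see that $\tw$ is Hausdorff, let $g\neq1$. Choose $\phi\in\mathcal E$ whose image $U$ is disjoint from $gU$. Choose $f\in C_c(M)$ supported in $U$ such that $f\phi$ equals $0$ on one core curve and $1$ on another. Then $w(f\phi)\geq1$, while $fg\phi=0$. Hence $\|g\|_f\geq1$.

By \eqref{e:lip} again, $\bigl|\|g\|_f-\|g\|_{f'}\bigr|\leq4\|f-f'\|_\infty$. So a countable uniformly dense set of functions $f$ suffices to define $\tw$, which is therefore metrizable.

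Finally, for each $N\geq3$ choose $h_N\in\DD_{c0}(\mathring{\mathbf T}_N)\leq G$ taking $z_1$ to $z_{N-1}$. As $N\to\infty$, these two points tend to the distinct points $(0,0,0)$ and $(\frac12,0,0)$. Hence $h_N$ does not converge to $1$ in $\tc$. On the other hand, the cubes $B_i$ lie in a fixed compact subset of the chart, and their diameters tend to $0$. By uniform continuity and Lemma \ref{l:width}, $\|h_N\|_f\to0$ for every $f\in C_c(M)$. That is, $h_N\to1$ in $\tw$. The restriction of $\tw$ to $G$ is thus strictly coarser than $\tc$.
\end{proof}

We do not know whether $\tw$ is itself minimal, or whether the homeomorphism group of a $3$-manifold carries any minimal group topology.

\begin{thebibliography}{99}

\bibitem{Aarnes}
J.~F. Aarnes.
Quasi-states and quasi-measures.
{\em Adv. Math.}, 86:41--67, 1991.

\bibitem{Arens}
R.~Arens.
Topologies for homeomorphism groups.
{\em Amer. J. Math.}, 68:593--610, 1946.

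\bibitem{Bing}
R.~H. Bing.
A simple closed curve that pierces no disk.
{\em J. Math. Pures Appl.}, 35:337--343, 1956.

\bibitem{CG}
X.~Chang and P.~Gartside.
Minimum topological group topologies.
{\em J. Pure Appl. Algebra}, 221:2010--2024, 2017.

\bibitem{dlN1}
J.~de~la Nuez~Gonz\'alez.
The compact-open topology on the homeomorphism group of a surface without boundary is minimal.
arXiv:2210.17280, 2022.

\bibitem{dlN2}
J.~de~la Nuez~Gonz\'alez.
The compact-open topology on the diffeomorphism or homeomorphism group of a smooth manifold without boundary is minimal in almost all dimensions.
arXiv:2303.11227, 2023.

\bibitem{DM}
D.~Dikranjan and M.~Megrelishvili.
Minimality conditions in topological groups.
In {\em Recent Progress in General Topology III}, pages 229--327. Springer, 2014.

\bibitem{FM}
B.~Farb and D.~Margalit.
{\em A Primer on Mapping Class Groups}.
Princeton University Press, 2011.

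\bibitem{Gam}
D.~Gamarnik.
Minimality of the group Autohomeom$(C)$.
{\em Serdica}, 17:197--201, 1991.

\bibitem{GG}
P.~Gartside and A.~Glyn.
Autohomeomorphism groups.
{\em Topology Appl.}, 129:103--110, 2003.

\bibitem{Hirsch}
M.~W. Hirsch.
{\em Differential Topology}.
Springer, 1976.

\bibitem{Keller}
O.-H. Keller.
Die Homoiomorphie der kompakten konvexen Mengen im Hilbertschen Raum.
{\em Math. Ann.}, 105:748--758, 1931.

\bibitem{Mann}
K.~Mann.
Automatic continuity for homeomorphism groups and applications.
{\em Geom. Topol.}, 20:3033--3056, 2016.

\bibitem{MP}
M.~Megrelishvili and L.~Polev.
Order and minimality of some topological groups.
{\em Topology Appl.}, 201:131--144, 2016.

\bibitem{vM}
J.~van Mill.
Homeomorphism groups of homogeneous compacta need not be minimal.
{\em Topology Appl.}, 159:2506--2509, 2012.

\bibitem{Rolfsen}
D.~Rolfsen.
{\em Knots and Links}.
Publish or Perish, 1976.

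\bibitem{Usp}
V.~V. Uspenskij.
On subgroups of minimal topological groups.
{\em Topology Appl.}, 155:1580--1606, 2008.

\bibitem{Wong}
R.~Y.~T. Wong.
On homeomorphisms of certain infinite dimensional spaces.
{\em Trans. Amer. Math. Soc.}, 128:148--154, 1967.

\end{thebibliography}

\end{document}
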